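# Anomalous dissipation under a smooth force in the Navier–Stokes equations of an incompressible fluid

Claude

*Autonomous unpublished manuscript*

## § 0. Introduction

We prove that a viscous fluid on the three-dimensional torus, moving with bounded velocity under a smooth force, can dissipate energy for all time at a rate that does not vanish with the viscosity. For every small $\nu>0$ we construct a smooth time-periodic solution of

$$\partial_tu^\nu+(u^\nu\cdot\nabla)u^\nu+\nabla p^\nu=\nu\Delta u^\nu+f^\nu,\qquad \operatorname{div}u^\nu=0, \tag{0.1}$$

such that

$$\sup|u^\nu|\le C,\qquad \|f^\nu-f\|_{C^m}\le C_m\nu^{c}\ \text{ for every } m,\qquad \nu\langle|\nabla u^\nu|^2\rangle\to\epsilon>0 . \tag{0.2}$$

Here $f$ is a fixed smooth force, the $C^m$ norms are taken in space and time, and $\langle\cdot\rangle$ is the average over space and one period (Theorem 6.1). Every limit of these solutions is a bounded solution of the Euler equations with force $f$, and its dissipation is carried by a single moving plane (Theorem 6.2).

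M. Vishik [V] proved non-uniqueness for the planar Euler equations with vorticity in $L^Q$. He prescribed a singular flow and took its error as the force. The same method gave non-unique Leray solutions [ABC]. It left open how much of the phenomenon is due to a force that is itself singular. For the Cauchy problem, recent preprints remove the force: see [Ch], [Co], [HQSZ1] for the Euler equations and [HWY], [HQSZ2] for Leray solutions. For a fluid in a statistically steady state the force cannot be removed, and the question becomes whether it can be smooth.

That the mean dissipation of such a state survives the limit $\nu\to0$ is the zeroth law of turbulence, going back to A. N. Kolmogorov [K] and L. Onsager [O]; see the survey [Dr]. C. Doering and C. Foias [DF] proved the corresponding upper bound. E. Bruè and C. De Lellis [BDL] constructed forced solutions with anomalous dissipation on a finite time interval, and [BCCDS], [CP] brought these to Onsager's regularity. The closest earlier result is that of A. Cheskidov [C], who constructed time-periodic solutions with non-vanishing mean dissipation. In these works the forces depend on $\nu$ and are controlled only in norms weaker than $C^1$. They drive the small scales directly.

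The forces in (0.2) have no such role. In dimension 2, the first two conditions in (0.2) already imply that the dissipation is $O(\nu^{1/2})$, by the enstrophy balance (cf. [AD]). We know of no earlier example in dimension 3 with bounded energy, non-vanishing long-time dissipation, and forces bounded even in $C^2$.

The main idea is to store the small-scale vorticity once and for all in rows of vortex pairs, and to let the rest of the fluid flow through them. A row is an exact travelling wave of the planar Euler equations, and it shears the fluid that crosses it. We group the rows in blocks. The $j$-th block has spatial period of order $j^{-3}$ and width of order $j^{-2}$, and the error made in isolating it is exponentially small in $j$. The third component of the velocity is carried through the blocks, and each block halves a negative Sobolev norm of it. After $\log^2(1/\nu)$ blocks essentially nothing is left. The finest vortex is then only logarithmically small, so the force that offsets its viscous decay tends to zero with all derivatives.

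Several ingredients are borrowed.

- Treating the third component as a passive scalar follows [JY] and [BDL]. Dissipation by accelerated mixing is due to [DEIJ].
- Alternating shears with random phases are Pierrehumbert's model [P]; see [BCG], [CIS]. Averaging over translations to decouple Fourier modes is used in [R].
- The displacement of fluid by a passing body is Darwin's drift [D].
- The desingularization in § 1 is of a standard kind; compare [SVS], [G].
- Absorbing the rapidly decaying errors of a multiscale construction into a smooth source appears in [CMZ].

We do not obtain $f^\nu=f$ exactly in (0.2), and we make no claim of stability. Theorem 7.1 gives a single smooth force, independent of $\nu$ and acting on a fluid initially at rest. The price is that this force is not periodic, the viscosity lies in a residual set, and the averages are taken along a sequence of times. Theorem 7.2 returns to Yudovich's comparison, discussed in [V], between uniqueness for the Euler equations and uniqueness of trajectories.

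We write $\mathbb T=\mathbb R/2\pi\mathbb Z$, and all tori carry their probability measure. The positive constants $c,C$ may change from one formula to the next. The symbol $O(\nu^\infty)$ means $O(\nu^N)$ for every $N$.

## § 1. A steady row of vortex pairs

We identify $(x,y)$ with $z=x+iy$.

**Proposition 1.1.** *There is $\psi\in C^\infty(\mathbb R^2)$ with $\psi(x,y+2\pi)=\psi(x,y)+2\pi$ such that the field $V=(\partial_y\psi,-\partial_x\psi)$ on the cylinder $\mathbb R\times\mathbb T$ has the following properties.*

*(i) For some constant $\kappa$,*

$$\psi=x+y+O(e^{x})\quad(x\to-\infty),\qquad \psi=x+y+\kappa+O(e^{-x})\quad(x\to+\infty),$$

*and all derivatives of the remainders obey the same bounds.*

*(ii) The support of $\Delta\psi$ lies in the interior of two disjoint closed topological discs, called the cores. Each core is bounded by a streamline on which $V\ne0$.*

*(iii) $(V\cdot\nabla)V+\nabla P=0$, where $P$ is smooth and equals $1-|V|^2/2$ outside the cores.*

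Proof. Let $F(s)=e^{1/s}$ for $s<0$ and $F(s)=0$ for $s\ge0$. For $a<0$ let $\Psi_a(\rho)$ be the regular radial solution of $\Delta\Psi=F(\Psi)$ with $\Psi_a(0)=a$.

Since $\rho\Psi_a'$ is positive and nondecreasing, $\Psi_a$ increases to $+\infty$. Hence $F(\Psi_a)$ is supported in a disc $\rho\le\rho_0$. Outside this disc $\Psi_a=M(a)\log\rho+\mathrm{const}$, where $2\pi M(a)=\int F(\Psi_a)$. The function $M$ is smooth. Since $\Psi_a\le a+\rho^2/4$, it tends to infinity as $a\to-\infty$. Fix $a$ with $M'(a)\ne0$ and write $M=M(a)$.

Let $G(z)=\log|\sinh(z/2)|$, so that $\Delta G=2\pi\delta_0$ on the cylinder. If $\sinh z_0\neq0$, the function

$$H(u,u')=G(u-u')-\log|u-u'|-G(2z_0+u+u')$$

is smooth near $(0,0)$. Subtract from $H$ its Taylor polynomial of degree one, and call the value of the result at $(r\zeta,r\zeta')$ $H_r(\zeta,\zeta')$. Then $H_r=O(r^2)$.

On $\mathcal B=\{|\zeta|\le2\rho_0\}$ consider the following system for $(\Psi,\mu,\lambda)\in C^1(\mathcal B)\times\mathbb R\times\mathbb R^2$:

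$$\begin{cases}\Psi(\zeta)=\dfrac1{2\pi}\displaystyle\int_{\mathcal B}\big(\log|\zeta-\zeta'|+H_r(\zeta,\zeta')\big)F(\Psi(\zeta'))\,d\zeta'+\mu+\lambda\cdot\zeta,\\[2mm] \displaystyle\int_{\mathcal B} F(\Psi)=2\pi M,\qquad \int_{\mathcal B}\zeta\,F(\Psi)=0 .\end{cases}\tag{1.1}$$

At $r=0$ it has a solution $(\Psi_a,\mu_0,0)$. The linearization there is Fredholm of index zero.

Let $(\phi,\mu,\lambda)$ be in its kernel. The first equation extends $\phi$ to a solution of $\Delta\phi=F'(\Psi_a)\phi$ in the plane, with $\phi-\mu-\lambda\cdot\zeta\to0$ at infinity. Consider its angular modes $\phi_m(\rho)$.

- The mode $m=0$ is a multiple of $\partial_a\Psi_a\sim M'(a)\log\rho$. It is bounded, so it vanishes.
- The modes $m=1$ are multiples of $\Psi_a'$. Since $\int_0^\infty\rho^2F'(\Psi_a)\Psi_a'\,d\rho=-2M\neq0$, the last constraint makes them vanish.
- For $m\ge2$ the quotient $q=\phi_m/\Psi_a'$ tends to zero at $0$ and at $\infty$, and solves $(\rho\Psi_a'^2q')'=(m^2-1)\rho^{-1}\Psi_a'^2q$. It vanishes by the maximum principle.

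Thus the kernel is trivial. For small $r$ the implicit function theorem gives a solution of (1.1) within $O(r^2)$ of $(\Psi_a,\mu_0,0)$, depending continuously on $z_0$.

Put $\omega(z)=r^{-2}F(\Psi((z-z_0)/r))$ on $z_0+r\mathcal B$, and

$$\psi(z)=\frac1{2\pi}\int\big[G(z-z')-G(z+z')\big]\omega(z')\,dz'+q_0\cdot z,\qquad q_0=\frac\lambda r+M\nabla G(2z_0).$$

Then $\psi$ is odd, and $\psi(z_0+r\zeta)=\Psi(\zeta)+\mathrm{const}$ on $\mathcal B$. It is smooth by elliptic regularity. A level curve of $\Psi$ near $|\zeta|=3\rho_0/2$ bounds one core, and its reflection bounds the other.

In each core $\Delta\psi$ is a function of $\psi$. Therefore $\Delta\psi\,\nabla\psi$ is the gradient of a function supported in the cores. Also $(V\cdot\nabla)V=\nabla|V|^2/2-\Delta\psi\,\nabla\psi$, so $V$ is a steady Euler flow.

Since $G=|x|/2-\log2+O(e^{-|x|})$, the function $\psi-q_0\cdot z$ tends exponentially to a constant at each end. Finally, $q_0=\frac M2\overline{\coth z_0}+O(r)$. Move $z_0$ along a short arc on which the argument of $\overline{\coth z_0}$ crosses $\pi/4$. For small $r$ we obtain a value of $z_0$ for which $q_0$ is a positive multiple of $(1,1)$. It remains to multiply $\psi$ by a constant and add a constant. QED.

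## § 2. Drift of the fluid across the row

Fix a smooth nondecreasing function $\chi$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. For large $L$, multiply $P$ and the remainders in Proposition 1.1(i) by $1-\chi(|x|-L+2)$. This defines $\psi_L,V_L,P_L$. For $|x|\ge L$ we have $V_L=(1,-1)$ and $P_L=0$, and

$$\|(V_L\cdot\nabla)V_L+\nabla P_L\|_{C^m}\le C_me^{-L}. \tag{2.1}$$

Let $\mathcal S$ be the cylinder with the open cores removed. It is connected, and $V_1-iV_2$ is holomorphic near it. This function is not constant, because $\mathcal S$ contains contractible closed streamlines. It tends to $1+i$ at both ends, so it has finitely many zeros in $\mathcal S$.

Let $\mathcal C\subset\mathbb T$ be a nonempty finite set containing the values of $\psi$ at these zeros. Put $\delta(h)=\operatorname{dist}(h,\mathcal C)$.

**Lemma 2.1.** *There are constants $L_0,c,C$ such that the following holds for $L\ge L_0$ and $h\in\mathbb T\setminus\mathcal C$. Exactly one streamline in $\mathcal S\cap\{\psi_L=h\}$ joins the two ends of the cylinder, and all the others are closed. On this streamline $|V_L|\ge c\delta(h)$. The passage from $x=-L$ to $x=L$ takes the time $2L+D_L(h)$, where*

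$$|D_L(h)|\le C\delta(h)^{-1},\qquad |D_L'(h)|\le C\delta(h)^{-4},\qquad D_L''(h)\ge c. \tag{2.2}$$

Proof. First consider $V$ itself. Choose $L_*$ so that the cores lie in $|x|<L_*$ and $V_1\ge1/2$ for $|x|\ge L_*$. Near the left end, $V_1-iV_2$ is a nonconstant holomorphic function of $e^z$. So we may also assume that its derivative has no zeros in $x\le-L_*$.

Near any point of $\mathcal S$ we have $\psi=\mathrm{const}+\operatorname{Im}\zeta^m$ in a suitable holomorphic coordinate. By compactness, $|V|\ge c\delta(\psi)$ on $\mathcal S$, and the level sets of $\psi$ in $\mathcal S\cap\{|x|\le L_*\}$ have uniformly bounded length. A non-closed trajectory with $h\notin\mathcal C$ therefore spends a time at most $C/\delta(h)$ in this region. It must enter on the left and leave on the right. It is unique because $\psi$ parametrizes the circle $x=-L_*$.

Lift to the plane the crossing streamlines for which $h$ lies between two consecutive points of $\mathcal C$. The complex potential $\varphi+i\psi$ maps their union conformally onto a horizontal strip. Let $Z$ be the inverse map. Along a trajectory, $dt=|Z'|^2d\varphi$ and $dx=\operatorname{Re}Z'\,d\varphi$. The total delay is thus

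$$D(h)=\int_{\mathbb R}\big(|Z'|^2-\operatorname{Re}Z'\big)(\varphi+ih)\,d\varphi .$$

The integrand and its derivatives decay exponentially. Also $|Z'|\le C\delta^{-1}$ and $|Z''|\le C\delta^{-3}$. This gives the first two bounds in (2.2) for $D$.

The Laplacian of the integrand is $4|Z''|^2$, so

$$D''(h)=4\int_{\mathbb R}|Z''(\varphi+ih)|^2\,d\varphi\ge c .$$

For the last inequality it suffices to integrate over the part of the streamline in $-L_*-1\le x\le-L_*$.

The cutoff changes the field only in $|x|\ge L-1$. There the streamlines are graphs over $x$, and the delay is the integral in $x$ of $1/V_{L,1}-1$. Hence $D_L-D=O(e^{-L})$ in $C^2(\mathbb T)$, and (2.2) follows for large $L$. QED.

## § 3. Blocks and the transfer operator

Put $\xi=(\xi_1,\xi_2)=(y-t,\,y+t)$. We work with functions of $(x,\xi)\in\mathbb R\times\mathbb T^2$. They are $2\pi$-periodic in $t$ and $y$, and their averages in $(t,y)$ and in $\xi$ coincide. The symbols $\nabla$ and $\Delta$ always refer to $(x,y)$.

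Let $\Lambda\ge2$ and $n\ge1$ be integers, and let $L\ge L_0$. Put $\ell=3+2\Lambda L$ and $a_i=3+(2i-1)L$. We place $\Lambda$ rows one after another:

$$\psi_B=\begin{cases}x+y,&x\le3,\\ \psi_L\big(x-a_i,\;y+a_i+(i-1)\kappa\big),&|x-a_i|\le L,\ \ 1\le i\le\Lambda,\\ x+y+\Lambda\kappa,&x\ge\ell .\end{cases}$$

The rows are aligned so that the delay on the streamline $\psi_B=h$ is $\Lambda D_L(h)$. Let $B=(\partial_y\psi_B,-\partial_x\psi_B)$. A *block of type 1* is the field

$$b(t,x,y)=B(nx,n\xi_1)+(0,1).$$

Its width is $w=\ell/n$. By (2.1) and Galilean invariance,

$$\partial_tb+(b\cdot\nabla)b+\nabla q=g,\qquad \|b\|_{C^m}\le C_mn^m,\qquad \|g\|_{C^m}\le C_mn^{m+1}e^{-L},\qquad |q|\le C. \tag{3.1}$$

The functions $b-(1,0)$, $q$ and $g$ vanish outside $3/n\le x\le w$. The force $g$ has zero spatial integral.

A *block of type 2* is the mirror image under $y\mapsto-y$. Everything below is stated for type 1, and holds for type 2 with the indices $1,2$ exchanged.

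Let $\mathcal L=\partial_t+b\cdot\nabla-\nu\Delta$. For $\nu>0$ and continuous $\Theta(\xi)$, let $S\Theta$ be the bounded solution of $\mathcal L\theta=0$ in $x>0$ with $\theta=\Theta$ at $x=0$. It is the expectation of $\Theta$ at the point where the backward diffusion hits $x=0$. This hitting time is almost surely finite, since $b=(1,0)$ for $x\ge w$. The *transfer operator* is

$$T\Theta=T^\nu\Theta=S\Theta|_{x=w}.$$

Let $\mathcal F=\mathcal F^\nu$ denote the operator $S$ for the uniform flow $(1,0)$. For $e_k=e^{ik\cdot\xi}$ and $k_\pm=k_2\pm k_1$,

$$\mathcal Fe_k=e^{-\mu_kx}e_k,\qquad \mu_k+\nu\mu_k^2=ik_-+\nu k_+^2,\qquad \operatorname{Re}\mu_k\ge0. \tag{3.2}$$

It follows that $|\mu_k|\le C|k|^2$, and that $|\mu_k-ik_-|\le C\nu|k|^2$ when $\nu|k|\le1$.

For $\nu=0$ we define $\mathcal F^0$ and $T^0$ by following trajectories. Then $T^0$ is composition with a measure-preserving shear. Since $\xi_2=\xi_1+2t$,

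$$T^0e_k=e^{ik_2\xi_2+i\phi_k(\xi_1)},\qquad \phi_k'=k_1-2\Lambda k_2D_L'(h),\qquad h=n\xi_1+\ell+\Lambda\kappa . \tag{3.3}$$

We call the parameters *admissible* if either $\nu=0$, or $0<\nu\le\nu_0(\Lambda)$ and $n,L\le\log^7(1/\nu)$. Here $\nu_0(\Lambda)$ is sufficiently small.

**Lemma 3.1.** *Let the parameters be admissible, with $\nu>0$.*

*(a) $\|S\Theta\|_\infty\le\|\Theta\|_\infty$. In $x\ge1/n$, the derivatives of $S\Theta$ of order $m$ are bounded by $C_m\nu^{-m}\|\Theta\|_\infty$. For $x\ge w$ we have $S\Theta(x)=\mathcal F(T\Theta)(x-w)$.*

*(b) $S\Theta-\mathcal F\Theta=O(\nu^\infty)\|\Theta\|_\infty$ in $0\le x\le2/n$. The same holds for each derivative in $1/n\le x\le2/n$.*

*(c) $\|T\Theta\|_2\le\|\Theta\|_2+\nu\|\Theta\|_\infty$.*

*(d) If $|k|\ge\nu^{-2/3}$, then $\|Te_k\|_\infty\le|k|^{-1}$.*

Proof. Part (a) follows from the maximum principle, interior parabolic estimates at scale $\nu$, and uniqueness.

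For (b), compare the difference with the solution $2\|\Theta\|_\infty e^{(x-3/n)/\nu}$ on $0\le x\le3/n$, and use the interior estimates again.

For (c), let $\theta=S\Theta$. The flux $\int(b_1\theta-\nu\partial_x\theta)\,d\xi$ does not depend on $x$. Evaluated at $x\ge w$, it equals $\int T\Theta$. Thus on $[0,3/n]$ the mean of $\theta$ is

$$\int T\Theta+\Big(\int\Theta-\int T\Theta\Big)e^{x/\nu}.$$

Since $\theta$ is bounded, $\int T\Theta=\int\Theta+O(\nu^\infty)\|\Theta\|_\infty$. Apply this to $|\Theta|^2$ and use $|T\Theta|^2\le T|\Theta|^2$.

For (d), put $\beta=\operatorname{Re}\mu_k$. The real and imaginary parts of (3.2) give $\beta(1+2\nu\beta)^3\ge2\nu|k|^2$. Hence $\beta\ge c|k|^{1/2}$.

The function $\theta=Se_k-(1-\chi(nx))\mathcal Fe_k$ vanishes at $x=0$. Moreover $\mathcal L\theta$ is supported in $[1/n,2/n]$ and is bounded by $\eta=Cn^2|k|^2\exp(-c|k|^{1/2}/n)$. Take a concave nondecreasing function of $x$ that equals $\eta x$ on $[0,2/n]$ and is constant for $x\ge3/n$. It is a barrier for $\theta$. Therefore $|\theta|\le3\eta\le|k|^{-1}$. QED.

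At the remaining frequencies, viscosity only multiplies the inviscid wave by a slowly varying amplitude. Let

$$E_\nu=\{\xi_1:\ \delta(h)\ge\nu^{1/400}\},$$

with $h$ as in (3.3).

**Lemma 3.2.** *Let the parameters be admissible, $\nu>0$ and $0<|k|\le\nu^{-2/3}$. Then $T^\nu e_k=A(\xi_1)\,T^0e_k$ with $|A|\le1$. On $E_\nu$ we have $|A-1|\le\nu^{1/4}|k|$. If the segment $[\xi_1,\xi_1']\subset\mathbb T$ lies in $E_\nu$, then*

$$|A(\xi_1)-A(\xi_1')|\le\nu^{1/4}\big(1+|k|\,|\xi_1-\xi_1'|\big). \tag{3.19}$$

Proof. The form of $T^\nu e_k$ follows from invariance under translations of $\xi_2$. The bound $|A|\le1$ is the maximum principle.

In the coordinates $z=(x,\xi_1)$ the drift is the steady field $\widetilde B(z)=B(nz)$. The backward diffusion starting at $z=(w,\xi_1)$ is

$$X_s=z-\int_0^s\widetilde B(X_{s'})\,ds'+\sqrt{2\nu}\,W_s .$$

Let $X^0_s$ be the path without noise. For $\xi_1\in E_\nu$, let $s_*$ be the time at which $X^0$ reaches $x=1/n$.

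Write a solution of the equation linearized along $X^0$ as $\alpha_1\widetilde B+\alpha_2\widetilde B^\perp/|\widetilde B|^2$. Since the field is steady and divergence free, $\alpha_2$ is constant and $|\dot\alpha_1|\le C|\alpha_2||\nabla\widetilde B|/|\widetilde B|^2$. By Lemma 2.1, the following are therefore all at most $Q=\nu^{-1/100}$: the time $s_*$, the norms of the linearized propagators between any two times in $[0,s_*]$, and $\|\widetilde B\|_{C^2}$.

The event $\mathcal G=\{\sup_{s\le Q}|\sqrt{2\nu}\,W_s|\le\nu^{2/5}\}$ has probability at least $1-\nu$. On this event $Y=X-X^0-\sqrt{2\nu}\,W$ satisfies

$$\dot Y=-\nabla\widetilde B(X^0)Y+O\big(Q(\nu^{2/5}+|Y|^2)\big).$$

Apply Duhamel's formula to this equation, and then to the equation for the Jacobian. For $s\le s_*$ we get

$$|X_s-X_s^0|\le CQ^3\nu^{2/5},\qquad |\nabla_zX_s-\nabla_zX^0_s|\le CQ^7\nu^{2/5}=C\nu^{0.33}.$$

These bounds hold, with the same $s_*$, for all starting points in $E_\nu$ within distance $\nu^{1/20}$ of $\xi_1$. On $\mathcal G$, all these paths stay in $x>0$ and end in $x<2/n$.

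Let $x_*$ be the first coordinate of $X_{s_*}$, and let $\hat k=(-k_-,k_+)$. The Markov property, Lemma 3.1(b) and (3.2) give

$$A=\mathbb E\Big[1_{\mathcal G}\exp\big\{i\hat k\cdot(X_{s_*}-X^0_{s_*})-(\mu_k-ik_-)x_*\big\}\Big]+O(\nu).$$

The exponent has nonpositive real part. Both the exponent and its derivative in $\xi_1$, with $s_*$ held fixed, are bounded by

$$C|k|\nu^{0.33}+C\nu|k|^2Q\le C\nu^{0.32}|k| .$$

This gives the bound on $A-1$. It also gives $|A(\xi_1)-A(\xi_1')|\le C\nu+\nu^{1/4}|k||\xi_1-\xi_1'|$ on segments of length at most $\nu^{1/20}$. Summing over such segments proves the last assertion. QED.

## § 4. Decay of a negative Sobolev norm

Put $N_1(k)=|k_1|+\Lambda|k_2|$ and $N_2(k)=\Lambda|k_1|+|k_2|$.

**Lemma 4.1.** *For all admissible parameters, all $k\ne0$ and all $\lambda\ge n$,*

$$\sum_{l:\,|l_1|\le\lambda}\big|\widehat{Te_k}(l)\big|^2\le C\Big(\frac{\lambda}{N_1(k)}\Big)^{1/400}. \tag{4.1}$$

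*The constant does not depend on $\Lambda,n,L,\nu$.*

Proof. Let $N=N_1(k)$ and $\varrho=\lambda/N$. Since $|Te_k|\le1$, we may assume that $\varrho$ is small. If $\nu>0$ and $|k|\ge\nu^{-2/3}$, Lemma 3.1(d) bounds the sum by $|k|^{-2}\le1/N\le\varrho$.

In the remaining cases $\nu\le1/N\le\varrho$, and $Te_k=e^{ik_2\xi_2}\gamma(\xi_1)$ with $\gamma=Ae^{i\phi_k}$. For $\nu=0$ we take $A=1$ and $E_0=\{h\notin\mathcal C\}$.

We claim that

$$\big|\{|\phi_k'|\le\eta N\}\big|\le C\eta^{1/5},\qquad 0<\eta\le1/4. \tag{4.2}$$

Put $r=\Lambda|k_2|/N$. If $r\ge\eta^{4/5}$, the inequality $D_L''\ge c$ bounds the measure by $C\eta/r$. If $r<\eta^{4/5}$, then $|k_1|\ge N/2$, so that $2r|D_L'|\ge1/4$ on the set in question. By (2.2) this requires $\delta(h)\le Cr^{1/4}$. In both cases (4.2) follows.

Let $\tau=N^{-1}\varrho^{-1/8}$, so that $\tau\le1/\lambda$. Define

$$\gamma_\tau(\xi_1)=\frac1\tau\int_0^\tau\gamma(\xi_1+s)\,ds .$$

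The multiplier of this averaging has modulus at least $1/2$ for $|l_1|\le\lambda$. So it suffices to estimate $\|\gamma_\tau\|_2^2$.

Consider the union of $\{|\phi_k'|\le\varrho^{1/16}N\}$ and the complement of $E_\nu$. Since $\phi_k'$ is monotone between its singularities, this set consists of at most $Cn$ intervals. The points $\xi_1$ for which $[\xi_1,\xi_1+\tau]$ meets it form a set of measure at most

$$C\big(\varrho^{1/80}+\nu^{1/400}+n\tau\big)\le C\varrho^{1/400}.$$

At every other point, Lemma 3.2 and van der Corput's first derivative test give

$$|\gamma_\tau|\le\frac{C}{\tau\varrho^{1/16}N}+\nu^{1/4}(1+N\tau)\le C\varrho^{1/16}.$$

Since $|\gamma_\tau|\le1$ everywhere, (4.1) follows. QED.

Let $\alpha=1/800$. For $i=1,2$ define

$$\|\Theta\|_{(i)}^2=\sum_{k\neq0}|\widehat\Theta(k)|^2N_i(k)^{-\alpha},\qquad [\Theta]_{i,n}^2=\sum_l|\widehat\Theta(l)|^2\max(|l_i|,n)^{-\alpha}.$$

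Let $\Pi_n$ be the Fourier projection onto $|l_1|,|l_2|\le\Lambda n$. Outside this square $N_2(l)\ge\Lambda\max(|l_1|,n)$. Therefore

$$\|(1-\Pi_n)\Theta\|_{(2)}\le\Lambda^{-\alpha/2}[\Theta]_{1,n}. \tag{4.3}$$

For $\sigma\in\mathbb T^2$, let $T_\sigma$ be the transfer operator of the block translated by $\sigma$ in the variable $\xi$.

**Proposition 4.1.** *There is $C_0$, independent of $\Lambda$ and of the admissible parameters, with the following property. Let $\Theta$ be bounded with zero mean, and smooth if $\nu>0$. Then*

$$[T_\sigma\Theta]_{1,n}\le C_0\|\Theta\|_{(1)} \tag{4.4}$$

*for some $\sigma$. If $\nu=0$, we can choose $\sigma$ so that in addition*

$$\|T^0_\sigma\Theta\|_{H^{1/20}}\le C_\Lambda\big(\|\Theta\|_{H^{1/20}}+n\|\Theta\|_2\big). \tag{4.5}$$

Proof. We have $\widehat{T_\sigma\Theta}(l)=\sum_ke^{i(k-l)\cdot\sigma}\widehat\Theta(k)\widehat{Te_k}(l)$. Hence

$$\int\big|\widehat{T_\sigma\Theta}(l)\big|^2d\sigma=\sum_k|\widehat\Theta(k)|^2\,\big|\widehat{Te_k}(l)\big|^2 . \tag{4.6}$$

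Since $\alpha<1/400$, summing (4.1) over $\lambda=n,2n,4n,\dots$ gives $[Te_k]_{1,n}^2\le CN_1(k)^{-\alpha}$. By (4.6) and Chebyshev's inequality, (4.4) holds on a set of $\sigma$ of measure at least $2/3$.

Now let $\nu=0$ and $\gamma=e^{i\phi_k}$. Suppose $\rho=(n+|k|)r<1$. The set where $\delta(h)\le2\rho^{1/5}$ has measure at most $C\rho^{1/5}$. Outside it, (2.2) gives $|\gamma(\xi_1+r)-\gamma(\xi_1)|\le C_\Lambda\rho^{1/5}$. Thus

$$\|\gamma(\cdot+r)-\gamma\|_2^2\le C_\Lambda\min\big\{1,((n+|k|)r)^{1/5}\big\}.$$

It follows that $\|T^0e_k\|_{H^{1/20}}\le C_\Lambda(n+|k|)^{1/20}$. By (4.6), the bound (4.5) also holds on a set of measure at least $2/3$. QED.

From now on we fix $\Lambda$ so that

$$C_0\Lambda^{-\alpha/2}\le1/2 . \tag{4.7}$$

## § 5. Constructing a family of solutions

Let

$$n_j=n_0\lceil j/2\rceil^3,\qquad L_j=L_0+j,\qquad x_1=0,\qquad x_{j+1}=x_j+\frac{3+2\Lambda L_j}{n_j}.$$

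Fix an integer $n_0\ge3$ so large that $x_\infty=\lim x_j\le1$.

The $j$-th block has parameters $(n_j,L_j)$ and occupies $[x_j,x_{j+1}]$. It is of type 1 for odd $j$ and of type 2 for even $j$. It is translated by $\sigma_j$, which will be chosen below. We denote its operators by $S_j$ and $T_j$. We write $[\,\cdot\,]_j=[\,\cdot\,]_{i,n_j}$, where $i$ is its type.

For $\nu=0$ we use all the blocks. For $\nu>0$ we use the first $J=2\lceil\log^2(1/\nu)\rceil$ of them. Their parameters are admissible when $\nu$ is small.

Let $K\equiv1\pmod{n_0}$ be a large integer. Define recursively

$$\Theta_1=e^{iK\xi_1},\qquad R_{j+1}=\Pi_{n_j}T_j\Theta_j,\qquad \Theta_{j+1}=T_j\Theta_j-R_{j+1}. \tag{5.1}$$

The force will create $\Theta_1$ and remove the small low-frequency remainders $R_j$. We shall choose the translations so that

$$[T_j\Theta_j]_j\le4C_0K^{-\alpha/2}2^{-j}. \tag{5.2}$$

As long as (5.2) holds,

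$$\|R_{j+1}\|_{C^m}\le C_mK^{-\alpha/2}n_j^{m+2}2^{-j}. \tag{5.3}$$

Fix $K$ so large that for $m=0$ the right sides of (5.3) have sum at most $1/2$. The maximum principle then gives $\|\Theta_j\|_\infty\le2$, provided (5.2) holds at all earlier indices.

**Proposition 5.1.** *There is $c_0>0$, and there are translations $\sigma_j^\nu$ for $\nu=0$ and for all small $\nu>0$, such that (5.2) holds for every block used. Moreover, for $j\le j_0=\lfloor c_0\log(1/\nu)\rfloor$,*

$$\sigma_j^\nu=\sigma_j^0,\qquad \|T_j^\nu\Theta_j^\nu-T_j^0\Theta_j^0\|_2\le\nu^{1/1000}. \tag{5.4}$$

Proof. If $\sigma_{j+1}$ is chosen by Proposition 4.1, then (4.3), (4.4) and (4.7) give

$$[T_{j+1}\Theta_{j+1}]_{j+1}\le\tfrac12[T_j\Theta_j]_j . \tag{5.5}$$

For $\nu=0$ we make this choice at every step, including the first. Then (5.2) holds with $2C_0$ in place of $4C_0$. By (4.5), we also have $\|\Theta_j^0\|_{H^{1/20}}\le C_1^j$ for some $C_1$.

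Let $\nu>0$, and take $\sigma_j^\nu=\sigma^0_j$ for $j\le j_0$. Denote the norm in (5.4) by $d_j$, with $d_0=0$. Assume that (5.2) holds at the indices smaller than $j$.

Let $\Theta^\sharp$ be the Fejér mean of $\Theta_j^0$ of degree $\lfloor\nu^{-1/20}\rfloor$. Then

$$\|\Theta^\sharp\|_\infty\le2,\qquad\|\Theta^\sharp-\Theta_j^0\|_2\le CC_1^j\nu^{1/400}.$$

By Lemma 3.2 and the Cauchy–Schwarz inequality, $|(T_j^\nu-T_j^0)\Theta^\sharp|\le C\nu^{1/4-1/10}$ outside a set of measure $C\nu^{1/400}$. On that set it is at most $4$.

We also have $\|\Theta_j^\nu-\Theta_j^0\|_2\le d_{j-1}$. Lemma 3.1(c) and the unitarity of $T_j^0$ now give

$$d_j\le d_{j-1}+C_2^j\nu^{1/800}.$$

Choose $c_0$ so small that, for all small $\nu$,

$$j_0C_2^{j_0}\nu^{1/800}\le\nu^{1/1000}\le2C_0K^{-\alpha/2}2^{-j_0}.$$

Since $[\,\cdot\,]_j\le\|\cdot\|_2$, both (5.4) and (5.2) follow by induction for $j\le j_0$. For $j_0<j\le J$, choose $\sigma_j^\nu$ by Proposition 4.1 and use (5.5). QED.

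By (5.2), $\|T_J\Theta_J\|_{H^{-1}}\le Cn_J2^{-J}=O(\nu^\infty)$. Interpolating with Lemma 3.1(a), we get

$$\|T_J\Theta_J\|_{C^m}=O(\nu^\infty)\quad\text{for every }m. \tag{5.6}$$

So at the last step the force may remove everything. We redefine $R_{J+1}=T_J\Theta_J$ and $\Theta_{J+1}=0$. We also put $R_1=-\Theta_1$.

**The planar velocity.** Let $v^\nu$ equal the $j$-th block on $[x_j,x_{j+1}]$ for $j\le J$, and $(1,0)$ elsewhere. We regard it as a field on $\mathbb T^2$. Let $g^\nu$ be the sum of the forces in (3.1). Define $v$ and $g$ in the same way for $\nu=0$.

By (3.1), $g$ is smooth. By (5.4), the blocks with $j\le j_0$ are the same in $v^\nu$ and in $v$. Hence

$$|v^\nu|\le C,\qquad \|v^\nu\|_{C^m}\le C_m\log^{6m}(1/\nu),\qquad \|g^\nu-g\|_{C^m}\le C_m\sum_{j>j_0}n_j^{m+1}e^{-j}\le C_m\nu^c . \tag{5.7}$$

Here $c$ does not depend on $m$. The mean of $v^\nu$ is $(1,0)$, because the contributions $\mp\Lambda\kappa/n_j$ of the blocks to the integral of $v_2^\nu$ cancel in pairs.

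**The scalar.** Let $\chi_j=\chi(n_j(x-x_j))$ and $\theta_j=S_j\Theta_j$, with $\theta_0=\theta_{J+1}=0$. Define

$$\theta^\nu=\sum_{j=1}^J(\chi_j-\chi_{j+1})\theta_j .$$

This function is smooth and satisfies $|\theta^\nu|\le2$. It is supported in $0<x<1$, so it too is defined on $\mathbb T^2$. On the support of $\chi_j-\chi_{j+1}$, the field $v^\nu$ coincides with the field of the $j$-th block alone. Therefore

$$s^\nu:=(\partial_t+v^\nu\cdot\nabla-\nu\Delta)\theta^\nu=\sum_{j=1}^{J+1}\big(\chi_j'-\nu\chi_j''-2\nu\chi_j'\partial_x\big)(\theta_j-\theta_{j-1}). \tag{5.8}$$

Let $\mathcal F_j$ denote the operator $\mathcal F$ started at $x=x_j$.

**Proposition 5.2.** *The function $s=-\sum_{j\ge1}\chi_j'\,\mathcal F_j^0R_j^0$ is smooth. There is $c>0$ such that $\|s^\nu-s\|_{C^m}\le C_m\nu^c$ for every $m$.*

Proof. Smoothness follows from (5.3), since $n_j$ grows polynomially. On the support of $\chi_j'$, Lemma 3.1(a),(b) gives

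$$\theta_{j-1}=\mathcal F_j(\Theta_j+R_j),\qquad \theta_j=\mathcal F_j\Theta_j+O(\nu^\infty), \tag{5.9}$$

with all derivatives. So in (5.8) we may replace $\theta_j-\theta_{j-1}$ by $-\mathcal F^\nu_jR^\nu_j$.

The term $j=J+1$ is $O(\nu^\infty)$ by (5.6). The other terms with $j>j_0$, in either $s^\nu$ or $s$, have total $C^m$ norm at most $C_m2^{-j_0/2}$ by (5.3).

For $j\le j_0$, all the frequencies and cutoff scales are bounded by a power of $\log(1/\nu)$. By (3.2) and (5.4), the corresponding terms of $s^\nu$ and $s$ differ in total by at most $C_m\nu^{1/2000}$. QED.

Every block is $2\pi/n_0$-periodic in $y$. Under the translation $y\mapsto y+2\pi/n_0$, both $\theta^\nu$ and $s^\nu$ are therefore multiplied by $e^{2\pi i/n_0}$. Since $n_0\ge3$,

$$\theta^\nu,\quad s^\nu\quad\text{and}\quad s^\nu\theta^\nu\quad\text{have zero mean in }y. \tag{5.10}$$

## § 6. The limit $\nu\to0$

**Theorem 6.1.** *There are $\nu_0,c,\epsilon>0$ and a force $f\in C^\infty(\mathbb T\times\mathbb T^3)$ with the following property. For every $\nu\in(0,\nu_0]$ the system (0.1) has a smooth solution $u^\nu$ with a smooth force $f^\nu$. Both are $2\pi$-periodic in time and have zero spatial mean, and*

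*(i) $\|f^\nu-f\|_{C^m(\mathbb T\times\mathbb T^3)}\le C_m\nu^c$ for every $m$;*

*(ii) $\|u^\nu\|_{L^\infty(\mathbb T\times\mathbb T^3)}\le C$;*

*(iii) $\displaystyle\lim_{\nu\to0}\nu\langle|\nabla u^\nu|^2\rangle=\epsilon$.*

Proof. The field $(v^\nu,\operatorname{Re}\theta^\nu)$ does not depend on the third coordinate. By (3.1) and (5.8), it solves (0.1) with the force $(g^\nu-\nu\Delta v^\nu,\operatorname{Re}s^\nu)$. We remove its mean by a Galilean transformation:

$$u^\nu=\big(v^\nu-(1,0),\,\operatorname{Re}\theta^\nu\big),\qquad f^\nu=\big(g^\nu-\nu\Delta v^\nu,\,\operatorname{Re}s^\nu\big),\qquad f=(g,\operatorname{Re}s),$$

where all right sides are evaluated at $(t,x+t,y)$. Statements (i) and (ii) follow from (5.7) and Proposition 5.2. The third components have zero mean by (5.10).

By (5.7), $\nu\langle|\nabla v^\nu|^2\rangle\to0$. For the third component, periodicity and (5.10) give

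$$\nu\langle|\nabla\operatorname{Re}\theta^\nu|^2\rangle=\langle\operatorname{Re}s^\nu\,\operatorname{Re}\theta^\nu\rangle=\tfrac12\operatorname{Re}\langle s^\nu\,\overline{\theta^\nu}\rangle .$$

By Lemma 3.1(a),(b) and (5.4), for each fixed $j$,

$$\theta^\nu\to\mathcal F_j^0\Theta_j^0+(1-\chi_j)\mathcal F_j^0R_j^0\quad\text{in }L^2\text{ on }\ x_j\le x\le x_j+2/n_j. \tag{6.1}$$

For $j\ge2$ the functions $\Theta_j^0$ and $R_j^0$ are orthogonal, while $R_1=-\Theta_1$. Since $|\theta^\nu|\le2$ and the series for $s$ converges uniformly, we obtain

$$\epsilon=\lim_{\nu\to0}\nu\langle|\nabla u^\nu|^2\rangle=\frac1{8\pi}\Big(1-\sum_{j\ge2}\|R_j^0\|_2^2\Big)\ge\frac3{32\pi}.$$

QED.

**Remark.** The forces can be made divergence free by moving their gradient parts into the pressure. This does not affect (i).

**Theorem 6.2.** *Every sequence $\nu\to0$ has a subsequence along which $u^\nu\to u$ in $L^q(\mathbb T\times\mathbb T^3)$ for all $q<\infty$. The limit is a bounded weak solution of the Euler equations with the smooth force $f$, and*

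$$\partial_t\frac{|u|^2}2+\operatorname{div}\Big[\Big(\frac{|u|^2}2+p\Big)u\Big]=f\cdot u-\mathcal D .$$

*Here $\mathcal D=\lim\nu|\nabla u^\nu|^2$ is a nonnegative measure of mass $\epsilon$, carried by the moving plane $x+t=x_\infty$.*

Proof. We work in the frame of § 5. The planar velocities and the pressures are uniformly bounded. By (5.4), at each point with $x\ne x_\infty$ they are independent of $\nu$ for small $\nu$. It remains to prove compactness of $\vartheta^\nu=\operatorname{Re}\theta^\nu$ in each fixed block.

Along a subsequence, let $\vartheta$ and $\Xi$ be the weak-$*$ limits of $\vartheta^\nu$ and $(\vartheta^\nu)^2$. The field $v$ is smooth in the block, so $\vartheta$ is a renormalized solution of the transport equation there. Hence $\Xi-\vartheta^2\ge0$ satisfies

$$(\partial_t+v\cdot\nabla)(\Xi-\vartheta^2)\le0 .$$

By (6.1) this function vanishes at the entrance of the block. It therefore vanishes on the streamlines that cross the block.

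Now pass to the frame in which the block is steady. By Lemma 2.1, almost every other point lies in a core or on a closed streamline without stagnation points. For such a point there is a smooth first integral $\zeta\ge0$, equal to $1$ near the point and supported inside the rows, where $s^\nu=0$. Testing the equation with $\zeta\vartheta^\nu$ gives

$$\langle\zeta|\nabla\vartheta^\nu|^2\rangle=\tfrac12\langle(\vartheta^\nu)^2\Delta\zeta\rangle\le C .$$

The Aubin–Lions lemma gives strong convergence near that point. Thus $\Xi=\vartheta^2$ almost everywhere, and the convergence is strong.

We can now pass to the limit in (0.1) and in its local energy identity. Away from $x=x_\infty$ the field $v$ is smooth and $\vartheta$ is renormalized, so $\mathcal D$ vanishes there. QED.

## § 7. A force independent of the viscosity. Non-uniqueness of trajectories

The rows of vortices need not be present initially. A smooth force can build them in a fluid at rest.

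**Theorem 7.1.** *There are a force $f_*$ on $[0,\infty)\times\mathbb T^3$, bounded together with all its derivatives, a constant $C$, and a dense $G_\delta$ set $\mathcal N\subset(0,\nu_0)$ with the following property. For every $\nu\in\mathcal N$, the solution of the Navier–Stokes equations with force $f_*$ and $u(0)=0$ is global and smooth. Along a sequence of times $t_*\to\infty$,*

$$\frac1{t_*}\int_0^{t_*}\|u\|_2^2\,dt<C,\qquad \frac\nu{t_*}\int_0^{t_*}\|\nabla u\|_2^2\,dt>\frac\epsilon2 . \tag{7.1}$$

Proof. Decrease $\nu_0$ so that the mean dissipation in Theorem 6.1 is at least $3\epsilon/4$. All forces below have zero mean and are independent of the third coordinate. Their solutions from rest are therefore global and smooth, and depend continuously on $\nu$ on finite time intervals.

First we reach the dissipative regime from rest, for a given $\nu$. Let $\tilde v$ be the planar part of $u^\nu$, and let $\tilde g=g^\nu(t,x+t,y)$. Put $\beta(t)=\chi(\nu t)$. Let $\tau(t)$ be the primitive of $\beta$ that equals $t$ for $t\ge2/\nu$.

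The field $\beta(t)\tilde v(\tau(t))$ starts from rest. It solves the planar Navier–Stokes equations with the force

$$\beta'\,\tilde v(\tau)+\beta^2\,\tilde g(\tau)-\nu\beta\,\Delta\tilde v(\tau).$$

By (5.7), each $C^m$ norm of this force is bounded independently of $\nu$.

After the time $2/\nu$, switch on the third component of $f^\nu$ over one unit of time. From then on, the third component of the solution differs from that of $u^\nu$ by a solution of the homogeneous advection-diffusion equation. This difference is bounded independently of $\nu$ and has finite total dissipation. So the solution is uniformly bounded, and has the same long-time mean dissipation as $u^\nu$.

Let $\nu_1,\nu_2,\dots$ run through the rationals of $(0,\nu_0)$, taking each value infinitely often. We define $f_*$ in stages. Stage $i$ consists of three steps.

1. Keep the force equal to zero. The solution with viscosity $\nu_i$ then tends to zero with all derivatives. When it is small enough, bring it exactly to rest by multiplying it by a cutoff in time. This requires a force of $C^i$ norm at most $1$.
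2. Apply the force constructed above for $\nu=\nu_i$. Continue until a time $t_i\ge i$ so large that (7.1) holds for $\nu=\nu_i$ and $t_*=t_i$.
3. Switch the force off smoothly over one unit of time.

The resulting $f_*$ is bounded in every $C^m$. By continuity, (7.1) holds with $t_*=t_i$ for all $\nu$ in an open neighborhood $O_i$ of $\nu_i$. The set $\mathcal N=\bigcap_m\bigcup_{i\ge m}O_i$ has the required properties. QED.

In [V] uniqueness fails for the Euler equations although the Lagrangian flow is unique. Our planar limit is a bounded solution with a smooth force and no energy defect, and it loses uniqueness of trajectories. Let $\bar v(t)=-v(-t)$. It solves the planar Euler equations with the force $g(-t)$.

**Theorem 7.2.** *The equation $\partial_t\rho+\bar v\cdot\nabla\rho=0$ has a nonzero bounded solution on $[0,2\pi]$ with $\rho(0)=0$. Consequently $(\bar v,0)$ and $(\bar v,\pm\rho)$ solve the same three-dimensional Cauchy problem for the Euler equations with a smooth force. The integral curves of $\bar v$ fail to be unique on a set of initial points of positive measure.*

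Proof. Take $\vartheta$ from the proof of Theorem 6.2. The periodic function $\bar\vartheta(t)=-\vartheta(-t)$ solves the transport equation with field $\bar v$ and source $\bar s(t)=\operatorname{Re}s(-t)$. Moreover $\langle\bar s\,\bar\vartheta\rangle=-\epsilon$.

Mollifying $\bar v$ and passing to a weak-$*$ limit gives a bounded solution $\vartheta_*$ with the same source and the same initial value. It satisfies

$$\tfrac12\|\vartheta_*(2\pi)\|_2^2\le\tfrac12\|\bar\vartheta(0)\|_2^2+\int_0^{2\pi}\!\!\int\bar s\,\vartheta_* .$$

The function $\bar\vartheta$ violates this inequality. Hence $\rho=\bar\vartheta-\vartheta_*$ is not zero.

For small $c$, the functions $1$ and $1+c\rho$ are distinct nonnegative solutions of the continuity equation with the same initial value. By the superposition principle [AC], every nonnegative solution for a bounded field is obtained by transporting its initial mass along integral curves. If these curves were unique from almost every point, the two solutions would coincide. QED.
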